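\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem,microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Hom}{Hom}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\ima}{\mathrm i}
\newcommand*{\ID}{\mathrm{id}}
\newcommand*{\QG}{\mathcal G}
\newcommand*{\com}{\Delta}
\newcommand*{\Hils}{\mathcal H}
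\newcommand*{\Hilsr}{\mathcal L}
\newcommand*{\Arc}{\mathcal A}
\newcommand*{\Pto}{\mathcal P}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}

\begin{document}
\title[Mapping class groups and the scaling constant]{Mapping class groups and the scaling constant\\ of a locally compact quantum group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that every locally compact quantum group gives
  projective unitary representations of the mapping class groups
  of surfaces with boundary.  They commute with corepresentations
  at the boundary and are compatible with gluing two surfaces
  along a circle.  Our main result computes their cohomology
  class: it is \(\nu^{\pm\ima\kappa_1/4}\), where \(\nu\) is the
  scaling constant and \(\kappa_1\) is the first
  Miller--Morita--Mumford class.  Thus the logarithm of the
  scaling constant is a central charge.
\end{abstract}

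\maketitle

\section{Introduction}
\label{sec:introduction}

This article builds representations of mapping class groups from
an arbitrary locally compact quantum group and computes their
central charge.  We are led to them by the theory of
square-integrable coactions of Alcides Buss and Ralf
Meyer~\cite{BM}.  We begin with the case of a group, where
everything is elementary.

Let \(G\) be a locally compact group.  Attach a copy of~\(G\) to
each edge of a finite connected graph with a base vertex.  Each
of the other vertices contributes an action of~\(G\) by gauge
transformations.  These actions are free and proper, so that the
associated representations are square-integrable, and we may
divide them out.  A spanning tree identifies the quotient with a
power of~\(G\).  Two such identifications differ by permutations
and the substitutions
\[
(s,t)\mapsto(s,st),\qquad t\mapsto t^{-1}.
\]
All these changes of variables are consistent because they are
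changes of coordinates on one space, \(\Hom(\pi,G)\), where
\(\pi\) is the fundamental group of the graph.  If the graph is a
spine of a surface of genus~\(g\) with one boundary circle, we get
a unitary representation of its mapping class group
\(\Gamma_{g,1}\) on \(L^2(G)^{\otimes2g}\).

Now let \((\QG,\com)\) be a locally compact quantum group and
let \(\Hilsr\) be the Hilbert space of its Haar
weight~\(\varphi\).  Buss and Meyer prove that the
square-integrable coactions are those contained in a multiple of
the regular one, and they point to generalised fixed points as the
next step.  For Hilbert spaces, dividing out a multiple of the
regular corepresentation means passing to the multiplicity space.
The two substitutions above become the multiplicative
unitary~\(W\) and a symmetry~\(U\) made from the modular
conjugations.  So each single step survives.  What is lost is the
orbit space, and with it the reason why different ways of dividing
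out agree.  We determine exactly how far they agree for graphs on
a surface.

The answer involves the \emph{scaling constant} \(\nu>0\), which
is defined by \(\varphi\circ\tau_t=\nu^{-t}\varphi\) for the
scaling group~\(\tau\).  It equals~\(1\) for groups, for Kac
algebras, and for compact and discrete quantum groups.  Johan
Kustermans and Stefaan Vaes~\cite{KV} had to allow for other
values, and examples were found by Alfons Van
Daele~\cite{VanDaele} and Stanis\l aw Lech
Woronowicz~\cite{Woronowicz}.  We give this constant a
topological meaning.  The operators \(W\) and~\(U\) always define
a projective unitary representation of \(\Gamma_{g,1}\) on
\(\Hilsr^{\otimes2g}\), and for \(g\ge4\) its class is
\[
\nu^{\pm\ima\kappa_1/4}\in H^2(\Gamma_{g,1};\T).
\]
The sign is universal and depends only on orientation
conventions.  In the language of conformal field theory,
\(\QG\) has central charge \(\pm\frac3\pi\log\nu\).  No
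hypothesis on~\(\QG\) is needed.

Representations of this kind are known in two quite different
situations.  For finite-dimensional Hopf algebras they arise from
combinatorial quantisation~\cite{AS}; see~\cite{Moulai} for a
recent computation of the central extensions.  The closest
precedent for our construction is the work of Catherine
Meusburger and Thomas Vo\ss~\cite{MV}, who let chord slides act
on tensor powers of a pivotal Hopf monoid, using a presentation
due to Bene~\cite{Bene}.  This needs a multiplication map on the
tensor square, a counit, and an antipode, none of which is
bounded on~\(\Hilsr\) in general, and no anomaly appears.
Secondly, Rinat Kashaev's quantum Teichm\"uller
theory~\cite{Kashaev} and its cluster
generalisation~\cite{FG} give infinite-dimensional projective
representations through identities for the quantum dilogarithm.
Kashaev's theory was derived from the quantum plane by Frenkel and
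Kim~\cite{FK}, and its central extension was computed by Funar
and Kashaev~\cite{FunarKashaev}.  Its gluing properties are
studied in~\cite{Teschner}, and those of the related Virasoro
conformal blocks in~\cite{BGKRX}.  We follow Kashaev's idea of
reading a pentagon equation as a relation between flips.  But we
use only the axioms of a locally compact quantum group and no
special functions.

The operator identities that we need are proved in
Section~\ref{sec:identities}.  Up to a scalar, they are the
axioms for a Kac system of Saad Baaj and Georges
Skandalis~\cite{BS}, and in this form they are known.  The value
of the scalar matters for us, so we compute it:
\[
\bigl(\Sigma(1\otimes U)W\bigr)^3=\nu^{-\ima/8}.
\]

We replace triangulations by decompositions into squares with
black and white corners, which are also used by
Mathews~\cite{Mathews}.  Section~\ref{sec:quadrangulations} finds
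all relations among the elementary moves between such
decompositions.  In Section~\ref{sec:representations} we see that
these relations are precisely the identities for \(W\)
and~\(U\).  This yields the representations.

In Section~\ref{sec:gluing} we attach a corepresentation
of~\(\QG\) or its dual to each marked point on the boundary.  It
is square-integrable whenever the same component has another point
of that colour.  These corepresentations describe the effect of
gluing two surfaces along a circle.  The formula for the
cohomology class is proved in Section~\ref{sec:anomaly}, by
comparing our moves with Witten's combinatorial cycle on the
moduli space of curves.

\section{Preliminaries on locally compact quantum groups}
\label{sec:preliminaries}

All facts in this section are taken from \cite{KV}
and~\cite[\S\S1--2]{KVvN}.  We keep the notation of~\cite{BM},
but mostly work with the von Neumann algebras \(M\)
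and~\(\hat M\) on~\(\Hilsr\) generated by \(\QG\) and its
dual~\(\hat\QG\).  Let
\(\Lambda\colon M\supseteq\dom\Lambda\to\Hilsr\) be the GNS map
of the left Haar weight, and let \(\sigma\) be its modular
automorphism group.  Let \(J\) and~\(\hat J\) be the modular
conjugations of the left Haar weights on \(M\) and~\(\hat M\).
Then
\begin{equation}
  \label{eq:right_multiplication}
  xJ\Lambda(y)=JyJ\Lambda(x),\qquad
  J\Lambda(xa)=\sigma_{\ima/2}(a)^*J\Lambda(x)
\end{equation}
for \(x,y\in\dom\Lambda\) and \(a\in\dom\sigma_{\ima/2}\).

The multiplicative unitary \(W\in M\mathbin{\bar\otimes}\hat M\)
is determined by
\[
(\omega\otimes\ID)(W^*)\Lambda(x)
=\Lambda\bigl((\omega\otimes\ID)\com(x)\bigr)
\qquad\text{for \(\omega\in M_*\), \(x\in\dom\Lambda\).}
\]
Together with~\eqref{eq:right_multiplication}, this gives
\begin{equation}
  \label{eq:exchange}
  (1\otimes JyJ)W^*\bigl(\xi\otimes\Lambda(x)\bigr)
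  =\com(x)\bigl(\xi\otimes J\Lambda(y)\bigr)
\end{equation}
for \(\xi\in\Hilsr\) and \(x,y\in\dom\Lambda\).  Let \(\Sigma\)
be the flip on \(\Hilsr\otimes\Hilsr\).  We have
\begin{gather}
  \label{eq:pentagon}
  W_{12}W_{13}W_{23}=W_{23}W_{12},\\
  \label{eq:comultiplications}
  \com(x)=W^*(1\otimes x)W,\qquad
  \hat\com(y)=\Sigma W(y\otimes1)W^*\Sigma,\\
  \label{eq:corepresentations}
  (\com\otimes\ID)(W)=W_{13}W_{23},\qquad
  (\ID\otimes\hat\com)(W)=W_{13}W_{12},\\
  \label{eq:conjugations}
  (\hat J\otimes J)W(\hat J\otimes J)=W^*,\qquad
  \hat JJ=\nu^{\ima/4}J\hat J.
\end{gather}

Put \(x^\natural\defeq\hat Jx\hat J\) for \(x\in M\).  This is
\(R(x^*)\) for the unitary antipode~\(R\).  Hence
\(x^\natural\in M\) and
\begin{equation}
  \label{eq:antipode}
  \com(x^\natural)
  =\Sigma(\hat J\otimes\hat J)\com(x)(\hat J\otimes\hat J)\Sigma.
\end{equation}
The same holds for \(\hat M\), \(\hat\com\), and~\(J\) instead of
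\(M\), \(\com\), and~\(\hat J\).

The modular element~\(\delta\) satisfies
\begin{equation}
  \label{eq:modular_element}
  \com(\delta)=\delta\otimes\delta,\qquad
  \hat J\delta\hat J=\delta^{-1},\qquad
  \sigma_t(\delta)=\nu^t\delta.
\end{equation}
We do not distinguish a bounded, densely defined operator from
its closure.  If \(x\in M\) and \(x\delta^{1/2}\) is bounded and
belongs to \(\dom\Lambda\), then \(x^\natural\in\dom\Lambda\) and
\begin{equation}
  \label{eq:right_GNS}
  \hat J\Lambda(x^\natural)=\Lambda(x\delta^{1/2}).
\end{equation}
Both sides describe the GNS map of the right Haar weight.

A unitary in \(M\mathbin{\bar\otimes}\Bound(\Hils)\) that
satisfies the first equation in~\eqref{eq:corepresentations} is
called a corepresentation of~\(\QG\).  A unitary in
\(\Bound(\Hils)\mathbin{\bar\otimes}\hat M\) that satisfies the
second one is called a corepresentation of~\(\hat\QG\).  We get
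right corepresentations as in~\cite{BM} by flipping the legs in
the first case and by taking the adjoint in the second.  In both
cases \(W\) is the regular corepresentation, and its multiples
are square-integrable by \cite[\S3]{BM}.

\section{Identities for the multiplicative unitary}
\label{sec:identities}

We define
\begin{alignat*}{2}
  U&\defeq\nu^{-\ima/8}\hat JJ,&\qquad
  C&\defeq\Sigma(1\otimes U)W,\\
  W'&\defeq(U\otimes1)W(U\otimes1),&\qquad
  W''&\defeq(U\otimes U)W(U\otimes U).
\end{alignat*}
Equation~\eqref{eq:conjugations} shows that \(U^*=U\), so that
\(U^2=1\).  Conjugation by~\(U\) maps \(M\) and~\(\hat M\) onto
their commutants.

In the group case, \(U\), \(W\), and~\(C\) are induced by the
maps \(t\mapsto t^{-1}\), \((s,t)\mapsto(s,st)\), and
\((s,t)\mapsto((st)^{-1},s)\).  The last one permutes three
elements with product~\(1\) cyclically.

\begin{lemma}
  \label{lem:easy_identities}
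  We have \(W'_{23}W_{13}W_{12}=W_{12}W'_{23}\) and
  \(WW''=W''W\).
\end{lemma}

\begin{proof}
  Equation~\eqref{eq:conjugations} gives
  \(W'=(J\otimes J)W^*(J\otimes J)\).  If \(y\in\hat M\), then
  \eqref{eq:comultiplications} and the dual version
  of~\eqref{eq:antipode} yield
  \[
  (W')^*(y\otimes1)W'
  =(J\otimes J)\Sigma\hat\com(JyJ)\Sigma(J\otimes J)
  =\hat\com(y).
  \]
  Hence \((W'_{23})^*W_{12}W'_{23}=W_{13}W_{12}\)
  by~\eqref{eq:corepresentations}.  The second assertion holds
  because \(W''\in M'\mathbin{\bar\otimes}\hat M'\).
\end{proof}

\begin{proposition}
  \label{pro:cube}
  We have \(C^3=\zeta\cdot1\) with \(\zeta\defeq\nu^{-\ima/8}\).
\end{proposition}

\begin{proof}
  For \(n\ge1\) and \(s\in\R\), let
  \(f_{n,s}(t)\defeq\exp(st-t^2/n)\) and
  \(e_{n,s}\defeq f_{n,s}(\log\delta)\).
  By~\eqref{eq:modular_element}, these elements are entire
  for~\(\sigma\), with
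  \(\sigma_z(e_{n,s})=f_{n,s}(\log\delta+z\log\nu)\).  Let
  \(\mathcal N\) be the set of all products \(x_0e_{n,s}\) with
  \(x_0\in\dom\Lambda\).  It is contained in \(\dom\Lambda\),
  strongly dense in~\(M\), and closed under
  \(x\mapsto x\delta^{1/2}\).

  Put \(\eta_x\defeq J\Lambda(x)\) for \(x\in\mathcal N\).  If
  \(x=x_0e_{n,s}\), then
  \(\eta_x=\sigma_{\ima/2}(e_{n,s})^*J\Lambda(x_0)\)
  by~\eqref{eq:right_multiplication}.  Hence these vectors are
  dense in~\(\Hilsr\), belong to \(\dom\delta^{1/2}\), and satisfy
  \begin{equation}
    \label{eq:eta_delta}
    \eta_{x\delta^{1/2}}=\nu^{-\ima/4}\delta^{1/2}\eta_x.
  \end{equation}
  The vectors
  \[
  T(x,y,z)\defeq\com(z^\natural)(\eta_x\otimes\eta_y),
  \qquad x,y,z\in\mathcal N,
  \]
  span a dense subspace of \(\Hilsr\otimes\Hilsr\).  Using
  \eqref{eq:comultiplications}, \eqref{eq:conjugations},
  and~\eqref{eq:exchange}, we compute
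  \begin{align*}
    W\,T(x,y,z)
    &=(1\otimes z^\natural)W(\eta_x\otimes\eta_y)\\
    &=(\hat J\otimes J)(1\otimes Jz^\natural J)
    W^*\bigl(\hat J\eta_x\otimes\Lambda(y)\bigr)\\
    &=(\hat J\otimes J)\com(y)
    \bigl(\hat J\eta_x\otimes J\Lambda(z^\natural)\bigr).
  \end{align*}
  Since \((1\otimes U)(\hat J\otimes J)
  =\nu^{-\ima/8}(\hat J\otimes\hat J)\),
  Equation~\eqref{eq:antipode} now gives
  \[
  C\,T(x,y,z)=\nu^{-\ima/8}\com(y^\natural)
  \bigl(\hat JJ\Lambda(z^\natural)\otimes\eta_x\bigr).
  \]
  Here \(\hat JJ\Lambda(z^\natural)
  =\nu^{\ima/4}\eta_{z\delta^{1/2}}\) by \eqref{eq:conjugations}
  and~\eqref{eq:right_GNS}.  Thus
  \[
  C\,T(x,y,z)=\nu^{\ima/8}\,T(z\delta^{1/2},x,y).
  \]
  We apply this three times and then use \eqref{eq:eta_delta}
  and~\eqref{eq:modular_element}:
  \begin{align*}
    C^3\,T(x,y,z)
    &=\nu^{3\ima/8}\,T(x\delta^{1/2},y\delta^{1/2},z\delta^{1/2})\\
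    &=\nu^{3\ima/8}\nu^{-\ima/2}\com(z^\natural\delta^{-1/2})
    (\delta^{1/2}\eta_x\otimes\delta^{1/2}\eta_y)\\
    &=\nu^{-\ima/8}\,T(x,y,z).\qedhere
  \end{align*}
\end{proof}

\section{Quadrangulations of surfaces}
\label{sec:quadrangulations}

This section is purely topological.  We describe the moves
between quadrangulations and a complete set of relations among
them.

\begin{definition}
  \label{def:marked}
  A \emph{marked surface} is a compact oriented surface~\(F\)
  with finitely many marked points on its boundary, coloured
  alternately black and white.  Every component must have a
  boundary, every boundary circle must contain marked points, and
  no component may be a disc with only two marked points.  The
  \emph{mapping class group} \(\Gamma(F)\) consists of the
  isotopy classes of homeomorphisms that fix the boundary
  pointwise.
\end{definition}

The marked points divide the boundary into \emph{boundary edges}.
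An \emph{arc} is an isotopy class of embedded paths from a black
to a white point that is not the class of a boundary edge.  Arcs
are \emph{compatible} if they have representatives with disjoint
interiors.  The sets of compatible arcs are the simplices of the
\emph{arc complex} \(\Arc(F)\).

Let \(l\) be the number of black points and put
\(n(F)\defeq l-2\chi(F)\).  Cutting along \(k\) compatible arcs
gives another marked surface, whose arc complex is the link of
that simplex.  This raises both \(l\) and~\(\chi\) by~\(k\) and
thus lowers \(n\) by~\(k\).  The connected marked surfaces with
\(n\le2\) are the square (\(n=0\)), the hexagon (\(n=1\)), the
octagon (\(n=2\)), and the annulus~\(A\) with two marked points
on each boundary circle (\(n=2\)).

\begin{theorem}[Harer~\cite{Harer:Stability}, see {\cite[Theorem 4.3]{Wahl}}]
  \label{the:Harer}
  The complex \(\Arc(F)\) is \((n(F)-2)\)-connected.
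\end{theorem}

For a connected surface of genus~\(g\) with \(r\)~boundary
circles, the bound in~\cite{Wahl} is \(4g+2r+l-6=n(F)-2\).  The
disconnected case follows because \(\Arc(F)\) is then a join.

In particular, there is an arc whenever \(n(F)\ge1\).  So every
set of compatible arcs extends to one with \(n(F)\) elements,
which cuts \(F\) into \(l-\chi(F)\) squares.  We call such a set
a \emph{quadrangulation}.  Each square has a \emph{diagonal}, by
which we always mean the one that joins its two black corners.

Removing one arc from a quadrangulation leaves squares and one
hexagon.  This hexagon has three arcs, which join opposite
corners.  A \emph{move} replaces one of them by another.  The
move is \emph{positive} if it shifts both end points one step
counterclockwise, and negative otherwise.  If \(a,b,c\) are the
black corners of the hexagon in counterclockwise order, then the
move from the arc at~\(b\) to the arc at~\(a\) is positive.  Its
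effect on the diagonals is
\begin{equation}
  \label{eq:move}
  (ab,bc)\longmapsto(ab,ac).
\end{equation}
We call it the move for the triple \((a,b,c)\).

Let \(X(F)\) be the two-dimensional complex with the
quadrangulations as vertices, the moves as edges, and \(2\)-cells
attached along the following loops.  In each case, all arcs
outside the piece in question stay fixed.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{rel:triangle} Three positive moves in one hexagon.

\item\label{rel:commute} The commutator of two moves in two
  disjoint hexagons.

\item\label{rel:pentagon} Number the corners of an octagon
  \(0,\dotsc,7\) counterclockwise, starting at any corner.  The
  loop is the first of the following two chains of positive
  moves, followed by the inverse of the second:
  \begin{gather*}
    \{03,36\}\to\{16,36\}\to\{16,14\}\to\{47,14\},\\
    \{03,36\}\to\{03,47\}\to\{14,47\}.
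  \end{gather*}

\item\label{rel:annulus} Let \(e\) be an embedded path in~\(A\)
  between its two black points.  Lift it to a path \([p,r]\) in
  the universal covering.  Let \(t\) be the generating deck
  transformation for which \(p,r,tp\) are in counterclockwise
  order, and put
  \[
  x\defeq[p,tp],\quad y\defeq[r,tr],\quad
  e_\pm\defeq[p,t^{\pm1}r].
  \]
  The moves for \((p,r,tp)\) and \((r,p,t^{-1}p)\) change the
  diagonals by \(\{e,e_-\}\to\{e,x\}\to\{e,e_+\}\).  The moves
  for \((r,p,t^{-1}r)\) and \((p,r,tr)\) change them by
  \(\{e,e_-\}\to\{e,y\}\to\{e,e_+\}\).  These two chains form the
  loop.
\end{enumerate}

\begin{proposition}
  \label{pro:simply_connected}
  The complex \(X(F)\) is connected and simply connected.
\end{proposition}

\begin{proof}
  We use induction on \(n=n(F)\).  For \(n=0\) and \(n=1\), we
  get a point and a filled triangle.

  Let \(n=2\).  Then \(\Arc(F)\) is a connected trivalent graph.
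  Its edges are the vertices of \(X(F)\), and its vertices
  correspond to the cells~\ref{rel:triangle}.  So the union of
  these cells is homotopy equivalent to \(\Arc(F)\), and we must
  check that the other cells kill the fundamental group of this
  graph.

  For two hexagons, the graph is \(K_{3,3}\), and
  \ref{rel:commute} fills all its \(4\)-cycles.  For the octagon,
  let \(d_j\) be the arc from \(3j\) to \(3j+3\), with
  \(j\in\Z/8\).  The graph is the cycle \(d_0,\dotsc,d_7\) with
  four chords \(d_jd_{j+4}\).  The cells~\ref{rel:pentagon} fill
  the eight cycles \(d_j,\dotsc,d_{j+4}\).  Four of them express
  the chords through the rim, and a fifth one kills the rim.  For
  the annulus, the arcs form two sequences
  \((\alpha_j)_{j\in\Z}\) and \((\beta_j)_{j\in\Z}\), one for
  each black end point.  The compatible pairs are
  \(\{\alpha_j,\alpha_{j+1}\}\), \(\{\beta_j,\beta_{j+1}\}\), and
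  \(\{\alpha_j,\beta_j\}\).  Thus the graph is an infinite
  ladder.  The four quadrangulations around one of its
  \(4\)-cycles share a diagonal~\(e\), and \ref{rel:annulus} fills
  this cycle.

  Now let \(n\ge3\).  Every cell of \(X(F)\) keeps at least one
  arc fixed.  Hence \(X(F)\) is covered by the subcomplexes
  \(X(F_\alpha)\), where \(F_\alpha\) is \(F\) cut along the
  arc~\(\alpha\).  The nerve of this covering is \(\Arc(F)\).
  Each non-empty intersection is the complex of a surface cut
  along several arcs, so that it is connected and simply
  connected by induction.  The nerve is connected and simply
  connected by Theorem~\ref{the:Harer}.  The same follows for
  \(X(F)\) by the Nerve Theorem \cite[Theorem 10.6]{Bjorner}.
\end{proof}

\section{Representations of mapping class groups}
\label{sec:representations}

We attach a copy of~\(\Hilsr\) to each square.  More precisely,
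we take a copy~\(\Hilsr_e\) for each orientation~\(e\) of its
diagonal, and we identify \(\Hilsr_e\) with \(\Hilsr_{\bar e}\)
using~\(U\), where \(\bar e\) is the opposite orientation.  This
is consistent because \(U^2=1\).  For a quadrangulation~\(q\),
let \(\Hils(q)\) be the tensor product of these spaces over all
squares of~\(q\).

To the positive move~\eqref{eq:move} we attach the unitary
\[
W\colon\Hilsr_{ab}\otimes\Hilsr_{bc}\to
\Hilsr_{ab}\otimes\Hilsr_{ac},
\]
tensored with the identity for the other squares.  The inverse
move gets the inverse unitary.  Thus an edge path~\(\gamma\)
in \(X(F)\) from \(q\) to~\(q'\) yields a unitary
\(Z(\gamma)\colon\Hils(q)\to\Hils(q')\).

\begin{theorem}
  \label{the:coherence}
  The map \(Z\) takes the value~\(\zeta\) on the
  loops~\ref{rel:triangle} and the value~\(1\) on the loops
  \ref{rel:commute}--\ref{rel:annulus}.  Hence \(Z(\gamma)\)
  depends only on the end points of~\(\gamma\), up to an integer
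  power of~\(\zeta\).
\end{theorem}

\begin{proof}
  When we write the target of the move for \((a,b,c)\) as
  \(\Hilsr_{ca}\otimes\Hilsr_{ab}\), its unitary becomes~\(C\).
  This space is the source of the next positive move, which
  belongs to \((c,a,b)\).  So \ref{rel:triangle} gives
  \(C^3=\zeta\) by Proposition~\ref{pro:cube}.  The two moves
  in~\ref{rel:commute} act on different tensor factors.

  Consider \ref{rel:pentagon} and assume first that the
  corner~\(0\) is black.  Call the corners \(4,6,0,2\) by the
  letters \(a,b,c,d\).  In terms of oriented diagonals, the two
  chains are
  \begin{gather*}
    (ab,bc,cd)\xrightarrow{W_{23}}(ab,bc,bd)
    \xrightarrow{W_{13}}(ab,bc,ad)
    \xrightarrow{W_{12}}(ab,ac,ad),\\
    (ab,bc,cd)\xrightarrow{W_{12}}(ab,ac,cd)
    \xrightarrow{W_{23}}(ab,ac,ad).
  \end{gather*}
  They agree by~\eqref{eq:pentagon}.  If \(0\) is white, call the
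  corners \(7,1,3,5\) by the letters \(a,b,c,d\).  Then the
  chains are
  \begin{gather*}
    (bc,ca,cd)\xrightarrow{W_{12}}(bc,ba,cd)
    \xrightarrow{W_{13}}(bc,ba,bd)
    \xrightarrow{W'_{23}}(bc,ba,ad),\\
    (bc,ca,cd)\xrightarrow{W'_{23}}(bc,ca,ad)
    \xrightarrow{W_{12}}(bc,ba,ad).
  \end{gather*}
  They agree by Lemma~\ref{lem:easy_identities}.

  The four moves in~\ref{rel:annulus} are, in the order listed
  there,
  \[
  (e,\bar e_-)\mapsto(e,x),\quad
  (\bar e,\bar x)\mapsto(\bar e,\bar e_+),\quad
  (\bar e,e_-)\mapsto(\bar e,\bar y),\quad
  (e,y)\mapsto(e,e_+).
  \]
  Write \(U_2\defeq1\otimes U\).  As maps from
  \(\Hilsr_e\otimes\Hilsr_{e_-}\) to
  \(\Hilsr_e\otimes\Hilsr_{e_+}\), the two chains give
  \[
  U_2W'U_2WU_2=W''WU_2\qquad\text{and}\qquad WU_2W'=WW''U_2.
  \]
  These agree by Lemma~\ref{lem:easy_identities} as well.  The
  last assertion now follows from
  Proposition~\ref{pro:simply_connected}.
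\end{proof}

We fix a quadrangulation~\(q\) and write \(\Hils(F)\) for
\(\Hils(q)\).  A mapping class \(f\in\Gamma(F)\) maps the squares
of~\(q\) and their corners to those of~\(fq\).  This gives a
unitary \(f_*\colon\Hils(q)\to\Hils(fq)\), and
\(f_*Z(\gamma)=Z(f\gamma)f_*\) for all paths~\(\gamma\).  Choose a
path~\(\gamma_f\) from \(fq\) to~\(q\) and put
\[
\rho_F(f)\defeq Z(\gamma_f)\circ f_*.
\]
Let \(\gamma_{f,h}\) be the loop at~\(q\) that runs through
\(\gamma_{fh}^{-1}\), \(f\gamma_h\), and~\(\gamma_f\), in this
order.  Then
\begin{equation}
  \label{eq:multiplier}
  \rho_F(f)\rho_F(h)=Z(\gamma_{f,h})\,\rho_F(fh).
\end{equation}

\begin{corollary}
  \label{cor:representation}
  The map \(\rho_F\) is a projective unitary representation
  of~\(\Gamma(F)\) on
  \(\Hils(F)\cong\Hilsr^{\otimes(l-\chi(F))}\).  Up to unitary
  equivalence and powers of~\(\zeta\), it is independent of all
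  choices.  If \(\nu=1\), it is a unitary representation.\qed
\end{corollary}

\begin{example}
  \label{exa:group}
  Let \(F_g\) be the surface of genus \(g\ge1\) with one boundary
  circle and two marked points.  Then
  \(\Gamma(F_g)=\Gamma_{g,1}\) and
  \(\Hils(F_g)\cong\Hilsr^{\otimes2g}\).  The diagonals of a
  quadrangulation are free generators of the fundamental
  group~\(\pi\) at the black point.  In the group case,
  \eqref{eq:move} is the substitution \((s,t)\mapsto(s,st)\).  So
  we recover the representation on \(L^2(\Hom(\pi,G))\) from the
  introduction.
\end{example}

\section{Boundary corepresentations and gluing}
\label{sec:gluing}

Cutting a surface along arcs of~\(q\) changes neither
\(\Hils(q)\) nor the unitaries of the remaining moves.  Cutting
along a closed curve is more subtle.  It requires the quantum
analogues of the gauge actions at the marked points.

Let \(v\) be a marked point of~\(F\).  Let \(x_0,\dotsc,x_k\) be
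the other ends of the boundary edges and arcs of~\(q\) at~\(v\),
listed in their order around~\(v\), where \(x_0\) precedes~\(v\)
on the oriented boundary.  Let \(Q_j\) be the square between the
edges to \(x_{j-1}\) and~\(x_j\).  Orient its diagonal~\(e_j\)
away from this corner if \(v\) is black, and from \(x_j\)
to~\(x_{j-1}\) if \(v\) is white.  We add a further copy
of~\(\Hilsr\), labelled~\(0\), and put
\begin{equation}
  \label{eq:boundary}
  V_v\defeq
  \begin{cases}
    W_{0,e_k}\dotsm W_{0,e_1}&\text{if \(v\) is black,}\\
    W_{e_k,0}\dotsm W_{e_1,0}&\text{if \(v\) is white.}
  \end{cases}
\end{equation}

\begin{proposition}
  \label{pro:boundary}
  The unitary \(V_v\) is a corepresentation on \(\Hils(q)\),
  of~\(\QG\) if \(v\) is black and of~\(\hat\QG\) if \(v\) is
  white.  All \(Z(\gamma)\) and all \(\rho_F(f)\) are
  intertwining operators for it.  If the component of~\(v\)
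  contains another marked point of the same colour, then \(V_v\)
  is a multiple of the regular corepresentation and hence
  square-integrable.
\end{proposition}

\begin{proof}
  A square occurs at most twice among the~\(Q_j\), and then with
  opposite orientations.  Since \(U\) conjugates \(M\)
  and~\(\hat M\) into their commutants, the legs in
  \(\Bound(\Hils(q))\) of different factors
  in~\eqref{eq:boundary} commute.  A product of corepresentations
  with this property is again a corepresentation.

  Next we express \(V_v\) through moves.  Replace \(v\) by three
  consecutive points \(v_-,u,v_+\), where \(v_\pm\) have the
  colour of~\(v\), and call the result~\(F^+\).  For
  \(0\le j\le k\), let \(q_j\) be the quadrangulation of~\(F^+\)
  with one extra square \((x_j,v_-,u,v_+)\), in which the corners
  of \(Q_1,\dotsc,Q_j\) at~\(v\) are moved to~\(v_-\) and the
  remaining ones to~\(v_+\).  Then \(q_{j-1}\) and~\(q_j\) differ
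  by one positive move, which replaces the arc \(v_+x_{j-1}\) by
  \(v_-x_j\).  If \(v\) is black, it is the move for
  \((v_-,v_+,c)\), where \(c\) is the other end of~\(e_j\).  Its
  unitary is \(W_{0,e_j}\) if we orient the extra diagonal from
  \(v_-\) to~\(v_+\).  If \(v\) is white, it is the move for
  \((x_j,x_{j-1},u)\).  Its unitary is \(W_{e_j,0}\) if we orient
  the extra diagonal towards~\(u\).  Thus \(V_v\) is the unitary
  of a path from \(q_0\) to~\(q_k\).

  Both \(q_0\) and~\(q_k\) consist of~\(q\) and a square attached
  to a boundary edge.  So a path~\(\gamma\) from \(q\) to~\(q'\)
  gives paths from \(q_0\) to~\(q'_0\) and from \(q_k\)
  to~\(q'_k\).  Theorem~\ref{the:coherence} for~\(F^+\) shows that
  \(Z(\gamma)\) conjugates \(V_v\) into \(\mu V'_v\) for a
  scalar~\(\mu\), where \(V'_v\) is defined using~\(q'\).  Since
  both \(V'_v\) and \(\mu V'_v\) are corepresentations,
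  \(\mu^2=\mu\), that is, \(\mu=1\).  The operators~\(f_*\) are
  intertwiners by definition, and hence so are the~\(\rho_F(f)\).

  Finally, let \(v'\) be another point of the same colour, and
  join \(v\) to~\(v'\) by an embedded path.  A neighbourhood of
  this path and the two boundary edges at~\(v\) is a square with
  corners \(x_0,v,x_k,v'\).  Extend it to a quadrangulation.  For
  this quadrangulation, \eqref{eq:boundary} has only one factor.
\end{proof}

Now let \(E\) be a connected marked surface with a boundary
circle~\(c\) that has exactly two marked points, \(b\) and~\(w\).
Let \(F\) be another connected marked surface, and let
\(F^\circ\) be \(F\) with an open disc removed.  We glue \(E\)
into the hole along~\(c\) and forget the points \(b\) and~\(w\).
This gives a marked surface \(F^\circ\cup E\), on which
\(\Gamma(F^\circ)\times\Gamma(E)\) acts.

For the annulus \(E=A\), the result is \(F^\circ\) itself with two
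marked points on the new boundary circle.  Let
\(\mathcal D\subseteq\Bound(\Hils(A))\) be the von Neumann
algebra generated by the slices of \(V_b\) and~\(V_w\) in this
case.

\begin{theorem}
  \label{the:gluing}
  There is a unitary
  \(\Hils(F^\circ\cup E)\cong\Hils(F)\otimes\Hils(E)\) for which
  the following hold, up to scalars.
  \begin{enumerate}[label=\textup{(\arabic*)}]
  \item Each \(f\in\Gamma(E)\) acts by \(1\otimes\rho_E(f)\).

  \item Each \(f\in\Gamma(F^\circ)\) acts by a finite word in
    unitaries on \(\Hils(F)\) and in \(V_b^{\pm1}\) and
    \(V_w^{\pm1}\), where the latter act on \(\Hils(E)\) and on
    one tensor factor of \(\Hils(F)\).  This word does not depend
    on~\(E\).

  \item If \(E\) has a second boundary circle, then the pair
    \((V_b,V_w)\) on \(\Hils(E)\) is a multiple of the pair on
    \(\Hils(A)\).  So it defines a normal representation
    \(\pi_E\colon\mathcal D\to\Bound(\Hils(E))\), and
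    \(f\in\Gamma(F^\circ)\) acts by
    \((\ID\otimes\pi_E)\bigl(\rho_{F^\circ\cup A}(f)\bigr)\).
  \end{enumerate}
\end{theorem}

\begin{proof}
  Fix a quadrangulation of~\(E\).  Let \(q\) be a quadrangulation
  of~\(F\) and let \(\alpha\) be an arc of~\(q\) or a boundary
  edge.  Open \(F\) along~\(\alpha\) and insert~\(E\), attaching
  the two edges of~\(c\) to the two sides of~\(\alpha\) with
  matching colours.  If \(\alpha\) is a boundary edge, we attach
  only one of them.  This yields a quadrangulation of
  \(F^\circ\cup E\), with the disc that contains~\(E\) placed at
  the midpoint of~\(\alpha\).  Its Hilbert space is
  \(\Hils(q)\otimes\Hils(E)\), and (1) is clear.

  We may change the pair \((q,\alpha)\) in two ways.  First, we
  may perform a move of~\(q\) that keeps~\(\alpha\).  This acts
  only on \(\Hils(q)\).  Secondly, if \(\alpha\) and~\(\alpha'\)
  are consecutive sides of a square~\(Q\) of~\(q\), we may
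  \emph{push} the disc across~\(Q\) from \(\alpha\)
  to~\(\alpha'\).  Gluing \(Q\) to~\(E\) along~\(\alpha\) gives
  the surface~\(E^+\) from the previous proof, with \(Q\) as the
  extra square.  The push is the path from \(q_0\) to~\(q_k\)
  constructed there, or its inverse.  So it acts by
  \(V_b^{\pm1}\) or \(V_w^{\pm1}\), up to factors~\(U\) that
  reorient the diagonal of~\(Q\).

  A sequence of these two operations that ends in a pair
  isomorphic to \((q,\alpha)\) determines an element
  of~\(\Gamma(F^\circ)\), which is independent of~\(E\) and acts
  as in~(2).  We claim that all elements arise in this way.  They
  form a subgroup.  It maps onto~\(\Gamma(F)\) because \(X(F)\)
  is connected, we may push the disc off an arc before moving
  that arc, and any two edges are joined by pushes.  By the
  Birman exact sequence \cite[\S4.2]{FM}, the kernel of
  \(\Gamma(F^\circ)\to\Gamma(F)\) is generated by the Dehn twist
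  about~\(c\) and the maps that drag the disc along loops
  in~\(F\).  Every loop is homotopic to a chain of pushes.  Four
  pushes around one square carry \(b\) and~\(w\) once around the
  boundary of~\(E^+\) and thus give the Dehn twist or its
  inverse.  This proves the claim and hence~(2).

  For (3), we may assume \(E\ne A\).  Then capping off~\(c\)
  gives a marked surface~\(F'\), and \(E=(F')^\circ\cup A\),
  where \(c\) is the free boundary circle of~\(A\).  In a
  quadrangulation built as above, only the two squares of~\(A\)
  meet~\(c\).  Since an orientation preserving homeomorphism
  exchanges the two boundary circles of~\(A\), the pair
  \((V_b,V_w)\) is a multiple of the one that
  generates~\(\mathcal D\).  The formula for the action follows
  by applying (2) to both \(E\) and~\(A\).
\end{proof}

By Proposition~\ref{pro:boundary}, \(\rho_E\) commutes with
\(V_b\) and~\(V_w\).  So the two halves of the surface interact
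only through this pair of corepresentations, which plays the role
of the label on a cutting circle in a modular functor.

\section{The Anomaly Theorem}
\label{sec:anomaly}

We can now compute the class of the projective representation of
\(\Gamma_{g,1}\) on \(\Hils(F_g)\cong\Hilsr^{\otimes2g}\).  Let
\(g\ge4\).  Then \(H_1(\Gamma_{g,1};\Z)=0\) and
\(H_2(\Gamma_{g,1};\Z)\cong\Z\).  The first
Miller--Morita--Mumford class is \(\kappa_1=12\lambda\), where the
Hodge class~\(\lambda\) generates \(H^2(\Gamma_{g,1};\Z)\cong\Z\)
(see \cite[Chapter 5]{FM}).  For \(z\in\T\) and an integral
class~\(\xi\), we write \(z^\xi\) for the image of~\(\xi\) under
the homomorphism \(\Z\to\T\), \(m\mapsto z^m\).

\begin{theorem}
  \label{the:anomaly}
  Let \((\QG,\com)\) be a locally compact quantum group with
  scaling constant~\(\nu\), and let \(g\ge4\).  The class
  of~\(\rho_{F_g}\) in \(H^2(\Gamma_{g,1};\T)\) is
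  \[
  \nu^{\pm\ima\kappa_1/4}=\nu^{\pm3\ima\lambda},
  \]
  where the sign depends neither on~\(\QG\) nor on~\(g\).  In
  particular, \(\rho_{F_g}\) may be rescaled to a unitary
  representation if and only if \(\nu^{3\ima}=1\).
\end{theorem}

The proof uses a combinatorial description of~\(\kappa_1\), which
we recall first.  Let \(S\) be a closed oriented surface of
genus~\(g\) with two marked points.  The \emph{Ptolemy complex}
\(\Pto\) has one cell for each isotopy class of decompositions
of~\(S\) into polygons whose vertices are the marked points.  This
cell is the product of the associahedra of the polygons.  Thus the
vertices of~\(\Pto\) are triangulations, its edges are flips, and
its \(2\)-cells are quadrilaterals and pentagons.  The
complex~\(\Pto\) is contractible~\cite{Harer:vcd}.

A pentagonal cell consists of the triangulations of a five-sided
polygon in~\(S\).  Number its corners counterclockwise, let
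\(t_j\) be the triangulation with both inner edges at the
corner~\(j\), and orient the cell by the cyclic order
\(t_0,t_3,t_1,t_4,t_2\).  Let \(\omega\) be the cochain that
is~\(1\) on these oriented pentagons and~\(0\) on the
quadrilaterals.  It is dual to Witten's cycle of ribbon graphs
with a five-valent vertex.

\begin{theorem}[Penner~\cite{Penner}, see also \cite{AC,Igusa}]
  \label{the:Penner}
  The cochain \(\omega\) is an invariant cocycle.  Its class in
  the rational cohomology of the pure mapping class group
  of~\(S\) is \(\pm12(\kappa_1+\psi_1+\psi_2)\), with a universal
  sign.  Here \(\psi_1\) and~\(\psi_2\) are the Chern classes of
  the cotangent lines at the marked points.
\end{theorem}

Since \(\Pto\) is contractible, any edge loop~\(\beta\) bounds a
chain, and the value of~\(\omega\) on this chain depends only
on~\(\beta\).  We denote it by \(\omega(\beta)\).

\begin{lemma}
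  \label{lem:count}
  Let \(\beta\) be a loop of flips inside one polygon, whose
  corners are numbered counterclockwise.  For corners
  \(a<b<c<d\), count the flip \(ac\to bd\) as \(+1\) and its
  inverse as~\(-1\).  Then \(\omega(\beta)\) is the total count
  along~\(\beta\).
\end{lemma}

\begin{proof}
  The loop bounds a chain in the associahedron of the polygon, so
  that it suffices to check this for the boundaries of
  \(2\)-cells.  The counts around a quadrilateral cancel.  Those
  along \(t_0,t_3,t_1,t_4,t_2,t_0\) are \(1,1,1,-1,-1\).
\end{proof}

We obtain \(S\) from~\(F_g\) by gluing its two boundary edges
together.  A quadrangulation~\(q\) of~\(F_g\) yields a
triangulation \(\Phi(q)\) of~\(S\) when we add all diagonals.  A
move in a hexagon becomes a path of two flips.  The first one
replaces the old arc by the third side of the triangle of black
corners, and the second one replaces a side of this triangle by
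the new arc.  This defines a \(\Gamma_{g,1}\)-equivariant
map~\(\Phi\) from edge paths in \(X(F_g)\) to edge paths
in~\(\Pto\).

For a path~\(\gamma\) in \(X(F_g)\), let \(\ell(\gamma)\) be the
number of positive moves minus the number of negative moves.  If
\(\gamma\) is a loop, we put
\begin{equation}
  \label{eq:area}
  \vartheta(\gamma)\defeq
  \tfrac16\bigl(\omega(\Phi\gamma)+2\ell(\gamma)\bigr).
\end{equation}

\begin{lemma}
  \label{lem:area}
  For every loop~\(\gamma\) in \(X(F_g)\), the number
  \(\vartheta(\gamma)\) is an integer and
  \(Z(\gamma)=\zeta^{\vartheta(\gamma)}\).
\end{lemma}

\begin{proof}
  The function \(\vartheta\) depends only on the \(1\)-cycle
  underlying~\(\gamma\), and it is additive.  By
  Proposition~\ref{pro:simply_connected} and
  Theorem~\ref{the:coherence}, it suffices to show that it
  is~\(1\) on~\ref{rel:triangle} and~\(0\) on the other relations.

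  For~\ref{rel:triangle}, all three moves pass through the
  triangulation that contains the black triangle.  So
  \(\Phi\gamma\) lies in a tree and \(\omega(\Phi\gamma)=0\).
  Since \(\ell(\gamma)=3\), we get \(\vartheta(\gamma)=1\).

  For~\ref{rel:commute}, the loop \(\Phi\gamma\) is filled by
  quadrilaterals and \(\ell(\gamma)=0\).

  For~\ref{rel:annulus}, we also have \(\ell(\gamma)=0\).  All
  triangulations on \(\Phi\gamma\) contain the edge~\(e\).
  Cutting \(A\) along~\(e\) gives a six-sided polygon.  Its half
  turn exchanges \(x\) and~\(y\) and fixes \(e_-\) and~\(e_+\),
  up to orientation.  Hence it exchanges the two chains and
  reverses \(\Phi\gamma\).  But it preserves~\(\omega\) on the
  associahedron.  Thus \(\omega(\Phi\gamma)=0\).

  For~\ref{rel:pentagon}, we use Lemma~\ref{lem:count}.  Consider
  a hexagon with corners \(v_0<\dotsb<v_5\).  The flip from one
  of its arcs to a side of the black triangle counts as
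  \[
  +1\ \text{ for }v_0v_3,\qquad
  \varepsilon\ \text{ for }v_1v_4,\qquad
  -1\ \text{ for }v_2v_5,
  \]
  where \(\varepsilon=-1\) if \(v_0\) is black and
  \(\varepsilon=1\) if \(v_0\) is white.  The count of a move is
  the number for the old arc minus the number for the new arc.
  For the two chains in~\ref{rel:pentagon}, we find
  \[
  \begin{array}{ccc|ccc}
    \text{hexagon}&\text{move}&\text{count}&
    \text{hexagon}&\text{move}&\text{count}\\\hline
    012367&03\to16&1-\varepsilon&034567&36\to47&\varepsilon+1\\
    123456&36\to14&-2&012347&03\to14&1-\varepsilon\\
    014567&16\to47&\varepsilon+1&&&
  \end{array}
  \]
  The sign \(\varepsilon\) is the same wherever it occurs because
  these hexagons all begin at the corner~\(0\).  Hence
  \(\omega(\Phi\gamma)=0-2=-2\).  Since \(\ell(\gamma)=3-2=1\),
  we get \(\vartheta(\gamma)=0\).
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:anomaly}}]
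  By \eqref{eq:multiplier} and Lemma~\ref{lem:area}, the class
  of~\(\rho_{F_g}\) is \(\zeta^\xi\), where \(\xi\) is the class
  of the integral \(2\)-cocycle
  \((f,h)\mapsto\vartheta(\gamma_{f,h})\).  We examine the two
  terms in~\eqref{eq:area}.  The function
  \[
  \ell(\gamma_{f,h})
  =\ell(\gamma_f)+\ell(\gamma_h)-\ell(\gamma_{fh})
  \]
  is a coboundary.  The vertex \(\Phi(q)\), the paths
  \(\Phi\gamma_f\), and fillings of the loops
  \(\Phi\gamma_{f,h}\) are the first three stages of an
  equivariant chain map from the bar resolution to the cellular
  chain complex of~\(\Pto\).  So
  \((f,h)\mapsto\omega(\Phi\gamma_{f,h})\) represents the
  pull-back of the class of~\(\omega\) to~\(\Gamma_{g,1}\), up to
  a universal sign.

  The group \(\Gamma_{g,1}\) fixes a tangent direction at each
  marked point of~\(S\), so that \(\psi_1\) and~\(\psi_2\) pull
  back to zero.  Theorem~\ref{the:Penner} now gives
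  \(6\xi=\pm12\kappa_1\) in rational cohomology.  Since
  \(H^2(\Gamma_{g,1};\Z)\) is torsion-free,
  \(\xi=\pm2\kappa_1\).  This yields the asserted formula because
  \(\zeta=\nu^{-\ima/8}\).  The last statement follows because
  \(z\mapsto z^\lambda\) is an isomorphism from~\(\T\) onto
  \(H^2(\Gamma_{g,1};\T)\).
\end{proof}

\begin{corollary}
  \label{cor:no_finite}
  Let \(g\ge4\).  If \(\log\nu\notin\pi\Q\), then
  \(\rho_{F_g}\) has no non-zero invariant subspace of finite
  dimension.
\end{corollary}

\begin{proof}
  Taking determinants on an invariant subspace of dimension~\(d\)
  trivialises the \(d\)th power of the class of~\(\rho_{F_g}\).
  Thus \(\nu^{3\ima d}=1\).
\end{proof}

\begin{remark}
  \label{rem:central_charge}
  The mapping class group representations of a conformal field
  theory with central charge~\(c\) have the class
  \(\exp(\pi\ima c)^\lambda\).  So Theorem~\ref{the:anomaly}
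  assigns to~\(\QG\) the central charge \(\pm\frac3\pi\log\nu\),
  modulo~\(2\).
\end{remark}

\section{Conclusion}
\label{sec:conclusion}

The changes of coordinates on \(\Hom(\pi,G)\) that come from a
surface have analogues for every locally compact quantum group,
and these are consistent up to scalars.  The resulting
representations of mapping class groups obey a gluing law, which
is expressed through corepresentations at the boundary.  Their
cohomology class depends on the quantum group only through its
scaling constant, and on the surface only through~\(\kappa_1\).
In particular, compact and discrete quantum groups and Kac
algebras give genuine unitary representations.  As
in~\cite{BM}, regularity plays no role.

There are three things that we have not done.  The cohomology
class determines \(\log\nu\) only modulo \(2\pi/3\).  We have not
compared our representations for the quantum \(ax+b\) groups with
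those of quantum Teichm\"uller theory.  And we do not treat closed
surfaces.  To cap off the last boundary circle, one has to divide
out the corepresentations \(V_b\) and~\(V_w\) on
\(\Hils(F_g)\).  These need not be square-integrable, already in
the group case, so that a different construction of generalised
fixed points would be required.

\end{document}
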